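# Hypersurfaces that are covered by four pencils of curvature circles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the hypersurfaces in $\mathbb R^5$ with four distinct principal curvatures whose lines of curvature are circles. Apart from the weakly reducible ones, which are known to arise from submanifolds of lower dimension, they form two explicit families. The first consists of envelopes of a conic of Dupin cyclides. The second is obtained by triality from intersections of three quadrics in $\mathbb P^7$. The result is local and makes no assumption on the cross ratio of the principal curvatures. As an application we show that, outside the weakly reducible case, the tangent spheres satisfy an equation of degree four.

**Contents.** 1. Introduction. 2. Invariants. 3. Focal nets. 4. Impossible nets. 5. Relations between the invariants. 6. Constructing Dupin hypersurfaces. 7. Combining the results.

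## 1. Introduction

In 1822 Charles Dupin described the cyclides, the surfaces all of whose lines of curvature are circles. The ring cyclide is the leading example in Lubbes' classification of the surfaces that contain two circles through a general point [9]. In this article we increase the dimension of the surface itself, and require the circles to be lines of curvature.

By a *Dupin hypersurface* we mean a connected hypersurface $M\subset\mathbb R^5$ with four distinct principal curvatures whose lines of curvature are circular arcs or line segments. Equivalently, each principal curvature is constant along its own lines of curvature. Thus $M$ is covered by four mutually orthogonal families of circles, which we call its *pencils*.

Pinkall solved the corresponding classification problem in $\mathbb R^4$ [11]. The cases of two and three principal curvatures were settled in all dimensions by Pinkall [12] and by Cecil and Jensen [5]. The next case is four principal curvatures in $\mathbb R^5$. It was studied under additional hypotheses by Niebergall [10], by Cecil and Jensen [6], and by Cecil, Chi and Jensen [3]. The last two papers assume that the cross ratio of the principal curvatures is constant, which fails for the examples of Pinkall and Thorbergsson [13]. See [2] for a survey.

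We state our results in Lie sphere geometry [1]. Let $V=\mathbb R^{6,2}$. The oriented spheres of $\mathbb R^5$ are the points of the *Lie quadric* $\langle x,x\rangle=0$ in $\mathbb P(V)$. The spheres tangent to $M$ at $p$ form a line $\ell(p)$ in this quadric, which contains the four *curvature spheres* $K_0,\dots,K_3$. The Dupin condition says that $K_j$ is constant along the circles of the $j$-th pencil.

A Dupin hypersurface is analytic and is an open subset of an irreducible algebraic hypersurface [4]. We therefore complexify freely and work near general points. An equation between functions is meant identically.

**Definition 1.**

**a)** $M$ is *weakly reducible* if the orthogonal distribution of one of its pencils is integrable.

**b)** Let $Q(s)=Q_0+2sQ_1+s^2Q_2$ be traceless self-adjoint operators on $V$ such that $Q(s)^2=c(s)\,\mathrm{id}$ with $c\neq0$. Put $q_i(x)=\langle Q_ix,x\rangle$. Consider the lines spanned by null vectors $K,K'$ in the two eigenspaces of some $Q(s)$, such that $\langle \dot Q(s)K,K'\rangle=0$ and $q_2$ has two distinct zeros on the line, different from $K$ and $K'$. We say that $M$ is of *envelope type* if its general lines $\ell(p)$ form an open subset of such a family.

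**c)** Let $\mathbf S\cong\mathbb C^8$ be a half-spin module of $V\otimes\mathbb C$, with its quadratic form. By triality, the lines in the Lie quadric correspond to the isotropic planes in $\mathbf S$. Let $\mathcal L$ be a Lagrangian subspace of the symplectic space $\operatorname{Hom}(\mathbb C^2,\mathbf S)$. The maps with isotropic image form an intersection of three quadrics in $\mathbb P(\mathcal L)\cong\mathbb P^7$. Consider the images of those maps of rank two at which the three quadrics are transversal. We say that $M$ is of *spinor type* if its general lines $\ell(p)$ form an open subset of such a family.

Weak reducibility was introduced by Dajczer, Florit and Tojeiro [8]. They describe such hypersurfaces by Ribaucour transformations of Dupin submanifolds of lower dimension, and we add nothing to their description. In b), each $Q(s)$ defines a four-dimensional Dupin cyclide, and $M$ is the envelope of these cyclides.

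**Theorem 1.** *A Dupin hypersurface in $\mathbb R^5$ is weakly reducible, of envelope type, or of spinor type.*

**Theorem 2.** *A hypersurface of envelope type or spinor type with four distinct principal curvatures is Dupin. Each of these two types contains real hypersurfaces that are neither weakly reducible nor of the other type.*

**Example 1.** Write $V=\mathbb C^3\oplus\mathbb C$ with the form $|z|^2-|y|^2$. For $a\ge1$ and $0\le r<1$ let
$$f_0=r(|z_1|^2-|z_2|^2)+\operatorname{Re}y^2,\qquad f_2=\operatorname{Im}\big(2\sqrt{1-r^2}\,z_1z_2+z_3^2\big),$$
$$f_1=\operatorname{Re}\big(2\sqrt{a^2-r^2}\,z_1z_2+az_3^2\big)+\sqrt{a^2-1}\,\operatorname{Im}y^2 .$$
The operators of these three forms anticommute, and the operator of $f_0+f_1\cos\theta+f_2\sin\theta$ has square $a^2\cos^2\theta+\sin^2\theta$. After substituting $s=\tan(\theta/2)$ and multiplying by $1+s^2$ we obtain data as in Definition 1b. For $(a,r)=(1,0)$ the envelope is Cartan's isoparametric hypersurface $|2z_1z_2+z_3^2|=\text{const}$ in $S^5$.

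A surface in $\mathbb R^3$ with at least three circles through a general point has degree at most four [9, Corollary 1]. The following is a counterpart for Dupin hypersurfaces.

**Corollary 1.** *If a Dupin hypersurface in $\mathbb R^5$ is not weakly reducible, then its tangent spheres lie in a quartic section of the Lie quadric.*

The proof uses eight invariants $A_j,B_j$ of third order, defined in §2. We show that they satisfy the relations in one row of Table 1, and that these relations imply the stated type.

**Table 1.** The relations hold after renumbering and a choice of signs.

| relations | type |
|---|---|
| at most one $B_j$ is nonzero | weakly reducible |
| $A_j=B_j$ for all $j$ | spinor |
| $A_1=A_3,\ \ B_1=B_3\neq0,\ \ A_0=B_2,\ \ A_2=B_0$ | envelope |

Moving frames are used as in [3, 6, 10, 11]. Instead of prolonging the resulting differential system, we restrict its obstructions to the complexified circles. There they become rational functions with too few poles to be nonzero.

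## 2. Invariants

Throughout, $\{i,j,k,l\}=\{0,1,2,3\}$ and $(a,b,c)$ is a cyclic permutation of $(1,2,3)$. Indices are added as in the Klein four-group.

We regard $\ell$ as a bundle of planes in $V$ and choose an area form $[\cdot,\cdot]$ on it. By Rodrigues' formula there are orthonormal vectors $Y_i\perp\ell$, a coframe $\omega_i$ and a connection $D$ on $\ell$ such that
$$du=Du+\sum_i[K_i,u]\,\omega_iY_i\tag{1}$$
for every section $u$ of $\ell$. The dual vector fields $X_i$ are tangent to the pencils.

Put $k_{ij}=[K_i,K_j]$ and $\omega_{ij}=\langle dY_i,Y_j\rangle$, and write $D=D^0-\tau'$, where $D^0$ preserves the area form. The $Y_j$-component of $d^2u=0$ is
$$K_j\,d\omega_j+(D^0K_j+\tau' K_j)\wedge\omega_j=\sum_iK_i\,\omega_i\wedge\omega_{ij}.\tag{2}$$
Let $H_{ij}=k_{ji}\omega_{ij}$ and $H_{jj}=[K_j,DK_j]$. Pairing (2) with $K_j$ gives $\sum_m H_{mj}\wedge\omega_m=0$. By Cartan's lemma, $H_{mn}=h(X_m,X_n,\cdot)$ for a cubic form $h$, which is unchanged when the $K_j$ are rescaled. The Dupin condition is $h_{jjj}=0$.

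We rescale the $K_j$ by complex factors so that $\sum K_j\otimes K_j=0$. Then $k_{ik}k_{jk}+k_{il}k_{jl}=0$. Define $K_j^*$ and $e_{ij}$ by
$$K_i=k_{ji}(K_j^*+e_{ij}K_j),\qquad \sum_{i\ne j}e_{ij}=0.$$
It follows that $e_{ij}$ depends only on $i+j$, and we write it as $e_{i+j}$. The differences $D_a=e_b-e_c$ are equal to $\pm k_{0a}^2/(k_{01}k_{02}k_{03})$. We normalize $D_1D_2D_3=1$.

The $X_j$ are now determined up to signs and a common factor. If the $K_j$ are numbered cyclically along $\ell$, then up to this factor $X_0,X_2$ are real and $X_1,X_3$ are imaginary. Our invariants are
$$A=\sum A_j\omega_j=\tfrac12\sum_mH_{mm},\qquad B_l=h_{ijk}.$$
Adding $u\in\ell$ to $Y_i$ changes $h_{jji}$ by $-k_{ij}[K_j,u]$, and these changes have sum zero over $j$. Hence $A$ and $B$ do not depend on the choice of the $Y_i$ modulo $\ell$.

**Lemma 1.** *We have $d\log D_a=-2e_aA$, or equivalently $de_a=2(e_a^2-\frac13\sum_b e_b^2)A$. There is a one-form $\tau$ such that*
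$$[X_i,X_j]=(e_{ij}A_j-\tau_j)X_i-(e_{ij}A_i-\tau_i)X_j-(e_{ik}-e_{il})(B_lX_k-B_kX_l).\tag{3}$$
*In particular, $M$ is weakly reducible if and only if at most one $B_j$ is nonzero.*

*Proof.* Write $D^0K_j=H_{jj}K_j^*+\rho_jK_j$. Pairing the derivative of $\sum K_j\otimes K_j=0$ with $K_k\otimes K_l$ gives $\rho_j=\rho+\frac12\sum_{i\ne j}e_{ij}H_{ii}$, where $\rho$ does not depend on $j$. Hence $d\log k_{ij}=2\rho-e_{ij}A$. The normalization forces $\rho=0$, which proves the first assertion.

Choose the $Y_i$ so that $h_{jji}=\frac23A_i$ for all $j\neq i$. Then $\rho_j=-\frac13\sum_i e_{ij}A_i\omega_i$, and the $K_j$-component of (2) is
$$d\omega_j=-(\rho_j+\tau')\wedge\omega_j+\sum_{i\ne j}e_{ij}\,\omega_i\wedge H_{ij}.$$
This is (3) with $\tau=\tau'$. ∎

A common rescaling of the $X_j$ changes $\tau$ by an exact form. We show in §3 that $d\tau=0$ if $M$ is not weakly reducible. In the rest of this section we assume $\tau=0$ and write $f_{,j}=X_jf$.

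**Lemma 2.** *There are functions $w_{ij}=w_{ji}$, $T$ and $T_j$ such that*
$$A_{i,j}=w_{ij}+e_{ij}(A_iA_j+3B_iB_j)+\tfrac12(e_{ik}-e_{il})(A_kB_l-A_lB_k),\tag{4}$$
$$B_{i,j}=w_{kl}+\tfrac12e_{ij}(5A_jB_i+3A_iB_j),\tag{5}$$
$$B_{j,j}=T+2\sum_ae_aA_{j+a}B_{j+a},\tag{6}$$
$$A_{j,j}=T_j+\tfrac12\sum_ae_a(A_{j+a}^2+3B_{j+a}^2).\tag{7}$$

*Proof.* Equation (7) defines $T_j$, and (4) expresses $dA=0$. The $X_1$-component of the Jacobi identity for $X_1,X_2,X_3$ is (5) for $B_{0,1}$. Its $X_0$-component is $\sum_aD_a(B_{a,a}-4e_aA_aB_a)=0$. This equation and its translates under the Klein group are equivalent to (6). ∎

For a sign vector $\chi\in\{\pm1\}^4$ with product $|\chi|$ we put
$$U_\chi=\sum_j\chi_j\big(A_j+|\chi|B_j\big).$$
The value of $h$ at $\sum\chi_jX_j$ is $6U_\chi$. Hence sign changes of the $X_j$ permute the functions $U_\chi$.

**Lemma 3.**

**a)** *There are functions $P_\chi$ such that for all $j$*
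$$\chi_jX_jU_\chi=P_\chi+T_j+\tfrac12U_\chi\sum_ae_a\chi_{j+a}\big(A_{j+a}+3|\chi|B_{j+a}\big).\tag{8}$$

**b)** *Suppose that $T_0=\dots=T_3$. If $\chi$ and $\psi$ differ only in the $j$-th sign, then $U_\psi X_jU_\chi=U_\chi X_jU_\psi$.*

*Proof.* Let $\epsilon_0=1$, and let $\epsilon_a$ be the character of the Klein group with kernel $\{0,a\}$. Put
$$Z_m=\sum_j\epsilon_m(j)X_j,\quad x_m=\sum_j\epsilon_m(j)(A_j+B_j),\quad y_m=\sum_j\epsilon_m(j)(A_j-B_j),\quad g_m=2x_m-y_m.$$
Let $\hat T=\sum\epsilon_1(j)T_j$ and $W=4(w_{01}-w_{23})$. For $m+n=1$, the Fourier transforms of (3)–(7) are
$$[Z_m,Z_n]=\tfrac12e_1(g_mZ_n-g_nZ_m)+\tfrac12D_1(y_{n+2}Z_{m+2}-y_{m+2}Z_{n+2}),$$
$$Z_mx_n=\hat T+e_1g_mx_n,$$
$$Z_my_n=\hat T+\epsilon_1(m)W+e_1\big(2y_my_n-\tfrac14x_my_n-\tfrac34y_mx_n\big)+\tfrac14D_1(x_{m+2}y_{n+2}-x_{n+2}y_{m+2}).$$
The cases $m+n=2,3$ follow by cyclic permutation. The second formula with $n=0$ is (8) for $\chi=(1,1,1,1)$. Sign changes give a).

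For b), put $R_{\chi,j}=\chi_j(U_\psi X_jU_\chi-U_\chi X_jU_\psi)$. We claim that $R_{\chi,j}$ does not depend on $j$. We may assume that $\chi=(1,1,1,1)$ and $U_\chi=x_0\ne0$. Then $Z_a\log x_0=e_ag_a$ and $U_\psi=y_0-2(A_j-B_j)$. Let
$$\Xi=-W-\tfrac12y_1Z_0\log x_0+\tfrac12e_1y_0g_1+\tfrac32e_1y_2y_3+\tfrac14e_1(x_0y_1-x_1y_0)+\tfrac14D_1(x_3y_2-x_2y_3).$$
Substituting the three formulas above gives
$$Z_2(e_3g_3)-Z_3(e_2g_2)-[Z_2,Z_3]\log x_0=D_1\Xi,\qquad \sum_j\epsilon_1(j)R_{\chi,j}=x_0\,\Xi .$$
The left side of the first equation vanishes, so $\Xi=0$. The same holds for $\epsilon_2$ and $\epsilon_3$, and the claim follows.

Since $R_{\chi,j}=R_{\psi,j}$, all the functions $R_{\chi,j}$ are equal. Since $R_{-\chi,j}=-R_{\chi,j}$, they vanish. ∎

## 3. Focal nets

We fix a pencil, say the one with index $0$. In a Minkowski chart $\mathbb R^{5,1}$ of the Lie quadric, the image of $K_0$ is a spacelike threefold $N$. The hypersurface $M$ is an open subset of the bundle of null normal lines of $N$. We extend $M$ to this whole bundle, whose fibers are conics.

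For a null normal $\xi$, let $S_\xi$ be the shape operator, with eigenvalues $\lambda_a$ and unit eigenvectors $v_a$. Let $C=C_\xi=\langle\nabla \mathrm{II},\xi\rangle$, which is a cubic form by the Codazzi equation. Let $\zeta\perp\xi$ be a unit normal, and let $\partial$ be the vertical vector with $\langle\partial\xi,\zeta\rangle=1$. Tangent vectors of $N$ are lifted to $M$ by the normal connection. We put
$$\delta_a=\lambda_c-\lambda_b,\qquad \Pi=\delta_1\delta_2\delta_3,\qquad \beta(v_a)=\sum_{b\neq a}\frac{C_{abb}}{\lambda_a-\lambda_b}=\sum_{b}\langle\nabla_{v_b}v_a,v_b\rangle .$$
The Dupin condition for the other three pencils is $C_{aaa}=0$. Hence $\beta(v_a)=-v_a\log(\delta_b\delta_c)$.

**Lemma 4.** *If $\xi$ is scaled so that $\Pi=1$, then $D_a=\delta_a$, and $X_0=\partial$, $X_a=\sqrt{D_a}\,v_a$ is a frame as in §2. For this frame $\tau=-\beta/2$. The null vectors $n$ with $S_\xi(n,n)=0$ are the multiples of $n=\sum\chi_aX_a$ with $\chi_1\chi_2\chi_3=1$. They satisfy*
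$$C_\xi(n,n,n)=6\Big(B_0+\sum\chi_aA_a\Big),\qquad S_\zeta(n,n)=2\Big(A_0+\sum\chi_aB_a\Big).\tag{9}$$

*Proof.* Lift $x\in N$ to $\hat x=(1,x,-\langle x,x\rangle/2)$, and a vector $v$ at $x$ to $\hat v=(0,v,-\langle x,v\rangle)$. In (1) we take
$$K_0=\hat x,\quad K_a=\hat\xi+\lambda_a\hat x,\quad Y_0=\hat\zeta,\quad Y_a=\hat v_a,\quad [\hat\xi,\hat x]=1.$$
Then $H_{00}=0$ and $H_{ab}=C_\xi(dx,v_a,v_b)+\langle d\xi,\zeta\rangle S_\zeta(v_a,v_b)$, also for $a=b$. Multiplying $K_a$ by $\sqrt{\delta_a}$ achieves the normalization of §2, with $-e_a$ the eigenvalues of the traceless part of $S_\xi$. This gives (9).

By (3), the divergence of $X_j$ with respect to $\omega_0\wedge\dots\wedge\omega_3$ is $-3\tau_j$. For an arbitrary scaling of $\xi$, this volume form is $\pm\Pi^{-1/3}\langle d\xi,\zeta\rangle\wedge\mathrm{vol}_N$, and $X_a=\delta_a^{1/2}\Pi^{-1/6}v_a$. Hence $\operatorname{div}X_0=0$ and
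$$\operatorname{div}X_a=\beta(X_a)+\tfrac12X_a\log(\delta_a/\Pi)=\tfrac32\beta(X_a).\qquad∎$$

We call the four vectors $n$ the *roots*. Let $\xi(s)$, $s\in\mathbb P^1$, be a quadratic parametrization of the null normals at a general point $x\in N$.

**Definition 2.** The matrices $S(s)=S_{\xi(s)}$ form the *net* of the pencil. The net is *irreducible* if they have no common eigenvector. A complex point $s$ is an *umbilic* if $S(s)$ has an eigenspace of dimension at least two, that is, if $S(s)=mm^T+\lambda\,\mathrm{id}$ for some vector $m$.

If $v_a$ is independent of $s$, then $B_b=B_c=0$. Hence the net is irreducible if two of $B_1,B_2,B_3$ are nonzero.

An umbilic $s_0(x)$ defines a hypersurface $t=s-s_0(x)=0$ in $M$. We write $\gamma$ for the restriction of $dt$ to horizontal vectors along $t=0$. If $\gamma=0$, then the line of $\xi(s_0)$ is parallel, and the Ricci equation gives
$$[S_{\xi(s_0)},S_\zeta]=0.\tag{10}$$

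**Lemma 5.** *Suppose that the net is irreducible.*

**a)** *At an umbilic, either $m=0$ and $s_0$ is real, or $\langle m,m\rangle\neq0$ and $\gamma$ vanishes on $m^\perp$.*

**b)** *The form $\beta$ does not depend on $s$.*

*Proof.* The covector $\beta$ is a rational function of $s$. We prove a) and show that $\beta$ is regular at every point $s_0$.

*Case 1: $s_0$ is not an umbilic.* Let $\varphi(y)=\det(y-S)$ and $v(y)=\operatorname{adj}(y-S)u$ for a general vector $u$. The coefficients of $v(y)$ form a basis, and $w(y)=\langle u,v(y)\rangle$ does not vanish at the eigenvalues.

By the Dupin condition, the polynomials $f(y)=d\varphi(y)(v(y))$ and $g(y)=C(v(y),v(y),v(y))$ are divisible by $\varphi$. At an eigenvalue we have $\operatorname{adj}(y-S)=vv^T/w$, so differentiation in $y$ gives $f'=-\varphi'\beta(v)-g'/(3w)$ there. Thus $\beta(v(y))$ is the remainder modulo $\varphi$ of the holomorphic function $-f/\varphi-g/(3w\varphi)$. Hence $\beta$ is regular.

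*Case 2: $\langle m,m\rangle\ne0$.* Suppose that $\lambda_1=\lambda_2$ at $s_0$. The plane spanned by $v_1,v_2$ extends holomorphically, with limit $m^\perp$. Let $\pi$ be the orthogonal projection onto it. Up to regular terms,
$$\beta=-d\log(\lambda_1-\lambda_2)\circ\pi .$$
Take a holomorphic null basis $u,u'$ of the plane with $\langle u,u'\rangle=1$, and put $p=S(u',u')$ and $q=S(u,u)$. Then $(\lambda_1-\lambda_2)^2=4pq$, and the eigenvectors are $\sqrt p\,u\pm\sqrt q\,u'$. The Dupin condition reads
$$p\,C(u,u,u)+3q\,C(u,u',u')=0,\qquad q\,C(u',u',u')+3p\,C(u,u,u')=0.$$
So $u\log(p^3q)$ and $u'\log(pq^3)$ are holomorphic. As $pq$ vanishes on $t=0$, both $u$ and $u'$ are tangent to this hypersurface. Thus $\gamma$ vanishes on $m^\perp$ and $\beta$ is regular.

*Case 3: $m=0$.* Then $s_0$ is real, since otherwise the net is spanned modulo scalars by one matrix. By Rellich's theorem the $v_a$ extend analytically across a general point of $t=0$. Hence $\beta$ is regular.

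*Case 4: $m\ne0$ is null.* We show that this does not occur. Here $s_0$ is not real. Take $\zeta$ orthogonal to $\xi(s_0)$ and its conjugate. Modulo scalars we can write $S=mm^T+tR$, where $R=S_\zeta$ at $t=0$ is a multiple of a real matrix. If $Rm\in\mathbb Cm$ at $t=0$, then $m\times\bar m$ is a common eigenvector. So $Rm\notin\mathbb Cm$, and $\gamma\neq0$ by (10).

Along a general complex circle of the $a$-th pencil, the other curvature spheres are everywhere different from $K_a$. This follows from the formula for them in the proof of Lemma 4, applied to that pencil. On $t=0$ we have $K_1=K_2=K_3$, so general circles of these pencils avoid $t=0$. Thus, on a finite cover where the three foliations are single-valued, this hypersurface is invariant. This means that $dt(v)=O(t)$ for each eigenvector $v$ of bounded size.

The vector $(1-yR)^{-1}m$ is an eigenvector whenever
$$t=y^2\langle m,Rm\rangle+y^3\langle m,R^2m\rangle+\cdots.$$
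Suppose that $\langle m,Rm\rangle\neq0$ at $t=0$. Then $y\sim t^{1/2}$, so $\gamma$ vanishes on $m$ and $Rm$. It also vanishes on the limit of the third eigenvector, which is orthogonal to both. Suppose instead that $\langle m,Rm\rangle=0$. Then $\langle Rm,Rm\rangle\ne0$ and $y\sim t^{1/3}$, so $\gamma$ vanishes on $m,Rm,R^2m$. In both cases $\gamma$ vanishes on a basis, a contradiction. ∎

**Proposition 1.** *If $M$ is not weakly reducible, then $d\tau=0$.*

*Proof.* We may assume that $B_1B_3\neq0$, so the nets of the pencils $0$ and $2$ are irreducible. By Lemmas 4 and 5, the kernel of $d\tau$ contains $X_0$ and $X_2$. If $d\tau\ne0$, then these two fields span the kernel of a closed form, which is integrable. This contradicts (3). ∎

## 4. Impossible nets

In §5 we meet a rational function on the circle whose poles lie at the umbilics. In this section we bound their number.

**Proposition 2.** *An irreducible net has at most two umbilics.*

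*Proof.* Suppose that $s_1,s_2,s_3$ are umbilics.

**Step 1: three curves.** The matrices $m_im_i^T$ span the net modulo scalars. By irreducibility the $m_i$ are linearly independent.

There cannot be two pairs of conjugate umbilics. Otherwise the linear relation between the four matrices would write the identity as $\operatorname{Re}(mm^T)+\operatorname{Re}(m'm'^T)$, which has at most two positive eigenvalues. So we may assume that $s_1$ is real and that $s_2,s_3$ are either real or conjugate. We call these the *real case* and the *conjugate case*.

Let $L_i=\hat\xi(s_i)+\lambda\hat x$ be the double curvature sphere at $s_i$. By Lemma 5a, on $m_i^\perp$ we have $dL_i\equiv\eta\,\hat x$ modulo $L_i$ for a linear form $\eta$, and $C(u,v,w)=\eta(u)\langle v,w\rangle$. Since $C$ is symmetric, $\eta=0$.

Hence $L_i$ moves on an algebraic curve $\Gamma_i$ in the Lie quadric, with a parameter $t_i$ whose gradient is proportional to $m_i$. The $t_i$ are coordinates on $N$. The six vectors $L_i,L_i'$ are linearly independent, and
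$$\langle\hat x,L_i\rangle=\langle\hat x,L_i'\rangle=0,\qquad\langle\hat x,L_i''\rangle\ne0,\qquad\langle L_i,L_j\rangle\ne0\quad(i\ne j).\tag{11}$$

Moreover $\gamma\neq0$ at each $s_i$. Indeed, at $s_1$ the matrix $S_\zeta$ is $\sum c_im_im_i^T$ modulo scalars, with $c_2c_3\ne0$. So (10) would make $m_1$ orthogonal to $m_2$ and $m_3$, and hence a common eigenvector.

**Step 2: if $\Gamma_3$ is a conic, then $\Gamma_2$ is not a conic and $L_1^\perp$ is tangent to $\Gamma_3$.**

First we show that the eigenvalues $\lambda_a(s)$ are not all polynomials. If they were, then $(S-\lambda_b)(S-\lambda_c)=f_a\,u_au_a^T$, where $u_a$ is a real primitive polynomial vector and $\deg f_a+2\deg u_a=4$. Irreducibility gives $\deg u_a\ge1$. Each umbilic is a zero of two of the $f_a$, so all $u_a$ are linear. They are orthogonal and nonzero for all real $s$. Thus their determinant is a real cubic form without real zeros, which is absurd.

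Now let $q$ be the quadratic form that vanishes at $y\in V$ when $y^\perp$ is tangent to $\Gamma_3$. It vanishes on $N$, and on the lines $\ell$ of the hypersurface $s=s_3$. Let $\lambda_a$ be the simple eigenvalue at $s_3$. Since $\gamma(m_3)\ne0$, the $a$-th pencil is transversal to this hypersurface, so $q(K_a)=0$ identically. By (11), the equation $q(\hat\xi+\lambda_a\hat x)=0$ has degree one in $\lambda_a$. Hence $\lambda_a$ is rational in $s$, and therefore a polynomial.

It follows that the quartic $(\lambda_b-\lambda_c)^2$ is not a square, so $s_3$ is its only multiple zero. Thus $\lambda_a$ is the double eigenvalue at $s_1$ and $s_2$, and $q(L_1)=0$. If $\Gamma_2$ were a conic, the same argument would give a second polynomial eigenvalue. This proves Step 2.

**Step 3: a cyclide.** Let $g_{ij}$ be the metric of $N$ in the coordinates $t_i$. In the conjugate case $g_{23}\neq0$. In the real case at most one $g_{ij}$ vanishes, by irreducibility, and we number the umbilics so that $g_{23}\ne0$.

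Fix a general real value of $t_1$. The vector $L_1'$ is spacelike, so $W=\langle L_1,L_1'\rangle^\perp/L_1$ has signature $(4,1)$. The map $\hat x$ immerses the level set of $t_1$ as a surface $F$ in the three-sphere of $W$.

For $i=2,3$, normalize $\langle L_1,L_i\rangle=1$ and let $c_i(t_i)$ be the image of $L_i$ in $V/\langle L_1,L_1'\rangle$. These two curves lie in an affine space modelled on $W$. By (11),
$$\Delta=c_2(t_2)-c_3(t_3)$$
is a sphere tangent to $F$. The second fundamental form of $F$ with respect to this sphere is nondegenerate and diagonal in $t_2,t_3$. As $g_{23}\ne0$, the surface $F$ is not umbilical and its coordinate lines are not lines of curvature.

The lines of curvature of $F$ are limits of the circles of the two pencils whose eigenvalues coincide at $s_1$. Along such a circle the lines $\ell$ span four dimensions. In the limit they span at most four, including $L_1$. Hence the lines of curvature of $F$ are circles, and $F$ is a Dupin cyclide.

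We use the classical normal form of a cyclide [1, 12]. We have $W=(V_1\oplus V_2)/(e_1+e_2)$, where $V_1$ and $V_2$ have signature $(2,1)$, the vector $e_1\in V_1$ is timelike, and $e_2\in V_2$ is nonzero. The tangent spheres are the classes of $x_1+x_2$ with $x_i\in V_i$ null, and the directions $[x_1],[x_2]$ are curvature line coordinates. For the sphere $\Delta$, these two directions are independent functions, and each depends on both $t_2$ and $t_3$.

**Step 4: the curves $c_2,c_3$ are conics, and in the real case either both or neither is a parabola.**

Represent $W$ as $e_1^\perp\oplus V_2$. For a coordinate $f$ write $\Delta f=f(c_2)-f(c_3)$. There is a function $\sigma(t_2,t_3)$ with $\Delta+\sigma(e_1+e_2)=x_1+x_2$. In conjugate null coordinates $z,z^*$ on $e_1^\perp$, and suitable coordinates on $V_2$, we obtain
$$\sigma^2=\Delta z\,\Delta z^*,\qquad\begin{cases}(\sigma+\Delta r)^2=\Delta y\,\Delta y^*&\text{if }e_2\text{ is not null},\\ (\sigma+\Delta r)\,\Delta w=(\Delta y)^2&\text{if }e_2\text{ is null}.\end{cases}$$
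In the last equation $\Delta w\neq0$, because $[x_2]$ is not constant.

Suppose first that $e_2$ is not null and $\Delta r=0$. This is the situation of Ivory's theorem on confocal conics. The vector $\Delta$ is null for the nondegenerate form $zz^*-yy^*$. Differentiation in $t_2$ and $t_3$ shows that the direction spaces of $c_2$ and $c_3$ are orthogonal. By (11) neither curve is a line, and the two direction spaces are different. So they are planes, each is the orthogonal of the other, and neither is totally isotropic. Thus both curves are conics. Each is a parabola if and only if its plane is degenerate, and this holds for both or for neither.

In all other cases $\sigma$ is a rational function on $\Gamma_2\times\Gamma_3$, so $\Delta z\,\Delta z^*$ is a square. Let $E_2$ be the space of functions on $\Gamma_2$, modulo constants, spanned by the differences $\sigma(\cdot,t_3)-\sigma(\cdot,t_3')$. Define $E_3$ similarly. Since $\Delta z/\sigma$ is a coordinate for $[x_1]$, there are two possibilities.

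- **(i)** The function $z$ is nonconstant on both curves. Then $\Delta z^*$ vanishes wherever $\Delta z$ does, and conversely. So $z^*$ is the same Möbius function of $z$ on both curves. It is not affine, and after a translation $z=u^2$ and $z^*\propto u^{-2}$. Thus $\sigma\propto u_2/u_3-u_3/u_2$ and $E_i=\langle u_i,u_i^{-1}\rangle$, and $u_2u_3$ is a coordinate for $[x_1]$.
- **(ii)** The function $z$ is constant on one curve and $z^*$ on the other. This occurs only in the conjugate case. Then $\sigma=u_2u_3$ and $E_i=\langle u_i\rangle$, and $z,z^*$ are affine functions of $u_i^2$ on $c_i$.

Suppose that $e_2$ is not null. The same analysis applies to $\sigma+\Delta r$, which has the same spaces $E_i$. In (i), its parameters are multiples of $u_i^{\pm1}$, with the same sign for $i=2,3$. Then $[x_1]$ and $[x_2]$ are dependent, which is impossible. In (ii), its parameters and the coordinate $r$ are affine in $u_i$. So all coordinates of $c_i$ are quadratic in $u_i$, and $c_i$ is a conic.

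Suppose that $e_2$ is null. If $w$ is constant on both curves, then we are in (ii). The coordinate $y$ is affine in $u_i$ and $r$ is quadratic, so again we get conics.

Otherwise we find two functions in some $E_i$ with poles of different orders at one point, which contradicts both (i) and (ii). Indeed, if $w$ is constant on only one curve, then we are in the real case, hence in (i), and $E_i=\langle y,y^2\rangle$ on that curve. If $w$ is nonconstant on both, then $\Delta y$ vanishes wherever $\Delta w$ does. So $y=Y(w)$ on both curves, for a rational function $Y$ that is not affine. Expand $(Y(w)-Y(w'))^2/(w-w')$ in $w$. At a finite pole of $Y$ of order $k$ we find the pole orders $2k$ and $2k-1$ in $E_2$. If $Y$ is a polynomial of degree $k$, we find the orders $2k-2$ and $2k-3$ at infinity. This proves Step 4.

**Step 5: conclusion.** The projection $\Gamma_2\to c_2$ is birational. A second point with the same image as $L_2$ would be another point of tangency of $\hat x^\perp$, and hence a null normal of $N$ in $\langle L_1,L_1',L_2\rangle$. The only such normals are $L_1$ and $L_2$.

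The center $\langle L_1,L_1'\rangle$ meets the Lie quadric only at $L_1$. So either $\Gamma_2$ is a conic, or $\Gamma_2=\Gamma_1$ is a rational normal quartic. The same holds for $\Gamma_3$. They are not both conics, by Step 2. They are not both equal to $\Gamma_1$, since the $L_i,L_i'$ span six dimensions. Hence we are in the real case, and we may assume that $\Gamma_2=\Gamma_1$ and that $\Gamma_3$ is a conic.

By Step 2 the conic $c_3$ is a parabola, and so is $c_2$. For a quartic parametrization $L$ of $\Gamma_1$ this means that
$$\langle L(t),L(t')\rangle=\big((t-t')\,b(t,t')\big)^2$$
with $b$ symmetric of bidegree $(1,1)$. The skew form $(t-t')b$ has rank two, so its square has rank three. Thus the real five-dimensional span of $\Gamma_1$ has a radical of dimension two and a null vector outside it. This gives a totally isotropic three-dimensional subspace of $\mathbb R^{6,2}$, which is impossible. ∎

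## 5. Relations between the invariants

In this section $M$ is not weakly reducible. By Proposition 1 we may use Lemmas 2 and 3. Put $\nu_j=4T_j-\sum_mT_m$.

**Lemma 6.** *Suppose that the net of the pencil $0$ is irreducible, and choose the chart so that $\beta=0$ at $x$. In the frame of Lemma 4, each root $n$ over $x$ satisfies*
$$\nu_0=\tfrac32\big\langle S^\circ_\xi n,\,S^\circ_{\mathrm{II}(n,n)}n\big\rangle-\tfrac16(\nabla_nC)_\xi(n,n,n),\tag{12}$$
*where $S^\circ$ denotes the traceless part.*

*Proof.* Such a chart exists, because a change of chart rescales $\hat x$ by a function with arbitrary differential at $x$. The frame of Lemma 4 then agrees, to first order along the fiber, with a frame for which $\tau=0$.

We may assume that $n=X_1+X_2+X_3$. Put $\alpha=A_0+\sum B_a$ and $\varepsilon=B_0+\sum A_a$. Equation (8) for $U_{(\pm1,1,1,1)}=\varepsilon\pm\alpha$ gives
$$\nu_0=3\Big(X_0\alpha-2\alpha\sum e_aB_a\Big)-\Big(n\varepsilon+2\varepsilon\sum e_aA_a\Big).$$

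Let $n(z)$ be a quadratic parametrization of the null cone of $T_xN$ with $\langle n',n'\rangle=-\frac14$, and choose $\xi(s)$ with $\langle\dot\xi,\dot\xi\rangle=1$. Put $f(s,z)=S_{\xi(s)}(n(z),n(z))$ and $g(z)=C_\xi(n(z),n(z),n(z))$. At a root we have $f'^2=-\langle Sn,Sn\rangle$, which is $1$ in the normalization of Lemma 4.

For the first bracket, choose $z$ so that $n'$ is proportional to $S^\circ n$ at our point. By (3),
$$[X_0,n]\equiv-\alpha\sum e_aX_a+\Big(\sum e_aB_a\Big)n\pmod{X_0}.$$
The first term moves the parameter $z$ and the second rescales $n$. Since $2\alpha=\dot f$ by (9), and $\dot z=-\dot f/f'$, the first bracket is $\frac12(f'^2\ddot f-f'\dot f\dot f')$. Now $S^\circ n=-2f'n'$. Expanding $\mathrm{II}(n,n)$ in the basis $\xi,\dot\xi,\ddot\xi$, we see that this bracket is half the scalar product in (12).

For the second bracket, $\beta=0$ and $C_{aaa}=0$ say that $C(v,v,v)=\det(v,Sv,Ev)$ for a symmetric matrix $E$. On the null cone this is a Jacobian of two quartics, one of which is $f$. Hence $f'g'=f''g$ at a root. When we move in the direction $n$, the root moves with velocity $-g/f'$. Therefore
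$$n(g)=(\nabla_nC)(n,n,n)-\frac{g^2f''}{f'^2},\qquad n(f')=\tfrac23g'-\frac{gf''}{f'}=-\frac{gf''}{3f'},$$
and so $n(g/f'^3)=(\nabla_nC)(n,n,n)/f'^3$. For arbitrary scalings of $\xi$ and $n$ we have $6\varepsilon=\pm\Pi^{2/3}g/f'^3$. Finally, $\beta=0$ and Lemma 1 give $n\log\Pi=-3\sum e_aA_a$. Thus the second bracket is $\frac16(\nabla_nC)(n,n,n)$. ∎

**Proposition 3.** *If the net of the $j$-th pencil is irreducible, then $\nu_j=0$.*

*Proof.* Let $j=0$. The right side of (12) is linear in $\xi$ and quartic in $n$. Let $\kappa$ be its quotient by $\langle S_\xi n,S_\xi n\rangle^2=f'^4$. It has the same value $\nu_0/\Pi$ for all four roots, so it is a rational section of $\mathcal O(-6)$ on the conic. We show that it has at most five poles, counted with multiplicity.

Away from the umbilics the quartic $f(s,\cdot)$ is not a square. It then has a simple root, so $\kappa$ is regular.

At a nonreal umbilic, the form $S_\zeta$ is not a multiple of the metric on $m^\perp$, since otherwise $m\times\bar m$ is a common eigenvector. So $\dot f\neq0$ at one of the two double roots. There $f'^2$ vanishes to first order, and $\kappa$ has a pole of order at most two.

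At a real umbilic the $v_a$ are analytic. If $\lambda_a-\lambda_b$ vanishes on $t=0$, then $v_a$ is tangent to $t=0$, because $v_a\log(\lambda_a-\lambda_b)=-\langle\nabla_{v_b}v_a,v_b\rangle$ is bounded. Let $\Lambda=\max|\delta_a|$. Up to units, $X_0=\Pi^{1/3}\partial_s$ and $X_a=\delta_a^{1/2}\Pi^{-1/6}v_a$. By Lemma 1, $A$ is $\Pi^{1/3}\Lambda^{-1}$ times a form with at most a logarithmic pole. We also have
$$e_a=O(\Lambda\Pi^{-1/3}),\qquad B_a^2=O(\delta_a\Pi^{1/3}),\qquad B_0=O(\Pi^{-1/3}\min|\delta_a|).$$
By (7), each term of $\nu_0/\Pi$ is therefore $O(1/\Pi)$ or $O(1/(\Lambda t^2))$. Irreducibility implies that $\Lambda$ vanishes to order at most one. So the pole order is at most $\max(2,\operatorname{ord}\Pi)$.

The classes of the matrices $mm^T$ modulo scalars form a smooth Veronese surface in $\mathbb P^4$. At a real umbilic with $m\neq0$, the order of $\Pi$ is the order of contact of the net with this surface.

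If the net spans a plane, its intersection with the surface is the base scheme of a pencil of conics. A fixed line of the pencil would give a common eigenvector, so this scheme has length four. By Proposition 2 the total pole order is at most five.

If the net spans a line, the intersection has length at most one, since secants and tangents have a common eigenvector. If no $S(s)$ is scalar, the total pole order is at most four. If one is scalar, then $\operatorname{ord}\Pi$ there is either four, with no other umbilic, or three, with at most one other umbilic of order one. Again the total is at most five. Hence $\kappa=0$. ∎

**Proposition 4.** *After renumbering and sign changes, the invariants satisfy the second or third row of Table 1.*

*Proof.* Suppose first that exactly two $B_j$ are nonzero, say $B_0=B_2=0$. Equation (6) gives $A_1B_1=A_3B_3$. Equation (5) for $B_0$ and $B_2$ determines $w_{01},w_{03},w_{12},w_{23}$, and we obtain
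$$B_{1,0}=e_1A_0B_1,\quad B_{1,1}=4e_2A_1B_1,\quad B_{1,2}=e_3A_2B_1,\quad B_{3,0}=e_3A_0B_3,$$
$$A_{1,0}=e_1A_0A_1+D_2A_2B_3,\quad A_{0,1}=e_1A_0A_1-D_3A_2B_3,\quad A_{3,0}=e_3A_0A_3-D_2A_2B_1.$$
Applying $X_0$ to $A_1B_1=A_3B_3$ gives $A_0A_1=A_2B_3$. The bracket formula (3) for $[X_0,X_1]\log B_1$ then reduces to $D_2^2A_2B_3=0$. So $A_2=0$, and by symmetry $A_0=0$.

Now $dA(X_0,X_2)=0$ gives $A_1B_3=A_3B_1$. If $A\neq0$, it follows that $B_1^2=B_3^2$. If $A=0$, the same follows from (7), because $T_0=T_2$ by Proposition 3. After a sign change we obtain the third row.

Suppose now that at least three $B_j$ are nonzero. All four nets are irreducible, so $T_0=\dots=T_3$. Number the curvature spheres cyclically. By complex conjugation, whether $U_\chi$ vanishes depends only on the pair $(|\chi|,\chi_0\chi_2)$. This divides the sign vectors into four classes, which are permuted transitively by sign changes.

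If both classes with the same $|\chi|$ vanish, we obtain the second row. If the classes $(1,-1)$ and $(-1,1)$ vanish, we obtain the third row. Every other pair of classes with different $|\chi|$ is carried to this one by sign changes and a cyclic shift of the indices. It remains to exclude that at most one class vanishes.

For $U_\chi\neq0$ put $p_\chi=(P_\chi+T_0)/U_\chi$. If $\chi$ and $\psi$ differ only in the $j$-th sign, then Lemma 3 gives
$$p_\chi+p_\psi=-\sum_ae_a\chi_{j+a}A_{j+a}.$$
Consider a square of sign vectors in which $\chi_k$ and $\chi_l$ are fixed. If $U\ne0$ at its four vertices, then comparing the two pairs of opposite edges gives
$$\chi_kA_k=\chi_lA_l.\tag{13}$$

If no class vanishes, then $A=0$ by (13). Equation (7) gives $e_a(B_0^2+B_a^2-B_b^2-B_c^2)=0$ for all $a$. At most one $e_a$ is zero, so the $B_j^2$ are equal in pairs. Then some $U_\chi$ vanishes, a contradiction.

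If exactly one class vanishes, we may take it to be $(-1,1)$. Together with (13) this gives
$$A_1=A_3,\quad B_1=B_3,\quad A_0=-A_2,\quad B_0=-B_2.$$
Hence
$$U_{(1,1,1,1)}=U_{(-1,1,-1,1)}=2(A_1+B_1),\qquad U_{(1,1,-1,-1)}=U_{(1,-1,-1,1)}=2(A_0+B_0).$$
We apply $X_1-X_3$ to the first identity and $X_0+X_2$ to the second. By (8) we find $A_j=-3B_j$ for all $j$. Then (8) shows that these two functions are constant, so all $B_j$ are constant. Now (6) gives $e_2(B_0^2-B_1^2)=0$. But $B_0/B_1$ is imaginary and nonzero, and $e_2=0$ would imply $A=0$ by Lemma 1. This contradiction completes the proof. ∎

## 6. Constructing Dupin hypersurfaces

We now integrate the relations of Table 1.

**Proposition 5.** *If the invariants satisfy the third row of Table 1, then $M$ is of envelope type.*

*Proof.* Both expressions in (9) vanish for the roots $n_\pm=-X_2\pm(X_1-X_3)$. The second shows that their directions do not depend on $\xi$. So they span a real plane field on $N$, and $\mathrm{II}(n_\pm,n_\pm)=0$.

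The distribution $\mathcal F=\langle X_0,X_2,X_1-X_3\rangle$ is therefore invariant under $X_0$, and by symmetry under $X_2$. Hence it is integrable. Since $B_1\ne0$, it is generated by $X_0$, $X_2$ and their bracket.

Differentiating $\mathrm{II}(n_\pm,n_\pm)=0$ and using $C(n_\pm,n_\pm,n_\pm)=0$, we see that $\nabla_{n_\pm}n_\pm$ is proportional to $n_\pm$. So $K_0$ maps each leaf $F_t$ of $\mathcal F$ onto a totally umbilical surface. This is part of a sphere, which spans a subspace $V_+$ of signature $(3,1)$. Similarly $K_2(F_t)$ spans a subspace $V_-$. By (1),
$$\langle dK_0,dK_2\rangle=k_{10}k_{12}(\omega_1^2-\omega_3^2),$$
which vanishes on $\mathcal F$. Hence $V_-=V_+^\perp$.

Let $\sigma_t$ be the involution that equals $\pm1$ on $V_\pm$, and put $f_t(x)=\langle\sigma_tx,x\rangle$. Differentiating $\sigma_tK_0=K_0$ gives $\langle\dot\sigma_tK_0,K_2\rangle=0$. So $f_t$ and $\dot f_t$ vanish on the lines of $F_t$.

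The Zariski closure of $F_t$ in $S^2\times S^2\cong(\mathbb P^1)^4$ is a real divisor that dominates both spheres. Its multidegree is at least $(1,1,1,1)$, so it is the whole divisor $\dot f_t=0$. Thus the quadratic forms that vanish on the lines of $F_t$ are spanned by $\langle x,x\rangle$, $f_t$ and $\dot f_t$.

The pencils $1$ and $3$ are transversal to $\mathcal F$. Hence every $f_{t'}$ vanishes at all spheres $K_1$ and $K_3$. The lines along a circle of the pencil $0$ or $2$ form a quadric cone. On this cone, a quadratic form that vanishes at these two points of each ruling is unique up to scale. So the ratios $f_{t'}/f_{t''}$ are constant along $X_0$ and $X_2$, and hence on $F_t$. It follows that the $\sigma_t$ span a space of dimension at most three.

For a fixed $K_1$, the linear map $\sigma\mapsto\sigma K_1\bmod K_1$ sends $\sigma_t$ to the line of $F_t$ through $K_1$. These lines form a smooth conic. Therefore the $\sigma_t$ also form a conic, that is, $\sigma_t$ is proportional to $Q(s(t))$ for a quadratic polynomial $Q$. Its square is scalar, and the zeros of $q_2$ on $\ell$ are $K_1$ and $K_3$. ∎

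**Proposition 6.** *A hypersurface with four distinct principal curvatures is of spinor type if and only if $h_{jjj}=0$ and $A_j=B_j$ for all $j$, for a suitable choice of signs. Every real third-order jet that satisfies these equations is realized by a real hypersurface of spinor type.*

*Proof.* The equations say that $h$ vanishes at the eight points $X_j$ and $\sum\chi_jX_j$ with $|\chi|=-1$. These points are the complete intersection in $\mathbb P^3$ of the three quadrics
$$r_a=\omega_0\omega_a+\omega_b\omega_c .$$
Let $I$ be their ideal, so that $\dim I_3=12$. The quartics with all partial derivatives in $I_3$ form the six-dimensional space $(I^2)_4$. No nonzero quintic has all partial derivatives in $(I^2)_4$. Here we use that ordinary and symbolic powers agree for a complete intersection.

Fix a line $\ell_0$ of the hypersurface and a grading $V\otimes\mathbb C=\ell_0\oplus\mathbb C^4\oplus\ell_0^*$. The nearby null lines are graphs over $\ell_0$. They have Darboux coordinates of weights $(1,1,2)$ in which the hypersurface is the one-jet graph of a function $f(p)=f_3+f_4+\cdots$ on its tangent space $E$. By (1), the form $h$ at $\ell_0$ is a constant multiple of $f_3$.

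Our equations are linear in the third derivatives of $f$, with coefficients that depend on the second derivatives. By the first paragraph, a solution is determined by $(f_3,f_4)$. Moreover $f_3\in I_3$, and for given $f_3$ the term $f_4$ lies in one coset of $(I^2)_4$.

We compare this with Definition 1c; see [7] for triality. The contact manifold of null lines is the reduction of $\mathbb P(\operatorname{Hom}(\mathbb C^2,\mathbf S))$ by $SL_2$, and the three quadrics are the moment map. Let $\lambda_0\in\mathcal L$ represent $\ell_0$. The grading splits $\operatorname{Hom}(\mathbb C^2,\mathbf S)$ into spaces of dimensions $4,8,4$, the middle one being the contact hyperplane.

Transversality at $\lambda_0$ means that $\mathcal L$ meets the first summand only in $\mathbb C\lambda_0$. Its associated graded space is then
$$\mathcal L_0=\mathbb C\lambda_0\oplus E\oplus E',$$
where $E'\cong\mathbb C^3$ is the annihilator of $\lambda_0$ in the last summand.

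The moment map on $E$ is the self-dual or anti-self-dual part of $\sum k_{ij}\omega_i\omega_j\,Y_i\wedge Y_j$, according to the choice of $\mathbf S$. For a suitable choice of signs, its components are nonzero multiples of the $r_a$. So in coordinates $(u,p,w)$ on $\mathcal L_0$, of weights $0,1,2$, the three quadrics are
$$u\,w_a=r_a(p).\tag{14}$$

The Lagrangians through $\lambda_0$ with graded space $\mathcal L_0$ are the graphs of the differentials of quadratic forms $G_3+G_4$, where $G_3$ is bilinear in $(p,w)$ and $G_4$ is quadratic in $w$. The generating function $f$ depends on $G$ equivariantly for the grading. Its first variation at $G=0$ is a constant multiple of the restriction $G(p,r(p))$. Hence, up to this constant,
$$f_3=G_3(p,r(p)),\qquad f_4=G_4(r(p))+(\text{terms quadratic in }G_3).$$

Thus $f_3\in I_3$. As $\ell_0$ was arbitrary, a hypersurface of spinor type satisfies our equations. These hypersurfaces realize every $f_3\in I_3$ and a full coset for $f_4$, so they are all the solutions.

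The equations are invariant under complex conjugation. If $f_3$ is real, then the coset contains a real $f_4$, and the corresponding solution is real by uniqueness. ∎

## 7. Combining the results

*Proof of Theorem 1.* If $M$ is not weakly reducible, then by Proposition 4 it satisfies the second or third row of Table 1. Propositions 5 and 6 give the type. ∎

*Proof of Theorem 2.* A hypersurface of spinor type is Dupin by Proposition 6.

Let $M$ be of envelope type. If we fix $s$ and $K$, then $K'$ can move along a curve. So $K$ is a curvature sphere that is constant along its line of curvature, and the same holds for $K'$. The two zeros of $q_2$ on $\ell$ are zeros of $q_0,q_1,q_2$. Decomposing such a zero into eigenvectors of $Q(s)$ shows that it lies on a line of the family for every nearby $s$. Thus all four curvature spheres satisfy the Dupin condition.

In an envelope, the focal manifold of $K$ is foliated by round spheres. Their null directions are roots that do not depend on $\xi$. By (9), there is a relation $A_j\pm B_i\pm B_k\pm B_l=0$. Proposition 6 provides real hypersurfaces of spinor type with general values of $A_j=B_j$ at a point. These are neither weakly reducible nor of envelope type.

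For Cartan's hypersurface in Example 1, a level set of $s$ is the unit tangent bundle of $S^2$. The pencils of $K$ and $K'$ span its contact distribution, and neither of the other two pencils is tangent to it. By (3), two of the $B_j$ are nonzero. The cross ratio is constant, so $A=0$. Hence this envelope is neither weakly reducible nor of spinor type. ∎

*Proof of Corollary 1.* For the envelope type, the tangent spheres satisfy $q_1^2-q_0q_2=0$.

For the spinor type, a point $x$ of the Lie quadric corresponds to a maximal isotropic subspace $\mathbf S_x\subset\mathbf S$. The point lies on a line if and only if $\mathbf S_x$ contains the corresponding plane. So the tangent spheres are zeros of the determinant of
$$\operatorname{Hom}(\mathbb C^2,\mathbf S_x)\to\operatorname{Hom}(\mathbb C^2,\mathbf S)/\mathcal L .$$
The spinor bundle has determinant $\mathcal O(-2)$, so this is a quartic form.

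To see that it is nonzero, we may degenerate $\mathcal L$ to $\mathcal L_0$. By (14), the isotropic elements of $\mathbb P(\mathcal L_0)$ form a variety of dimension four. Those of rank one have $u=0$ and $r(p)=0$, and form a variety of dimension at most two. The image of an element of rank two lies in a $\mathbb P^1$ of subspaces $\mathbf S_x$, and that of an element of rank one lies in a $\mathbb P^3$ of them. Hence the determinant vanishes on a set of dimension at most five, while the Lie quadric has dimension six. ∎
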